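\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{rems}{Remarks}

\newcommand{\mc}{\mathcal}
\newcommand{\ot}{\otimes}
\newcommand{\g}{\mathfrak g}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\bA}{\mathbb A}
\newcommand{\bH}{\mathbb H}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sEnd}{\mc End}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Cohomology vanishing for exact symplectic varieties]{A noncommutative deformation of Frobenius and cohomology vanishing for exact symplectic varieties}
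\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth variety with an exact symplectic form $d\eta$ over an algebraically closed field of characteristic $p>0$, and let $\pi:X\to Y$ be projective. We show that the Kodaira vanishing theorem holds for $\pi$ if the Brauer classes of the scalar multiples of $\eta$ are trivial \'etale locally on $Y$. No Frobenius splitting, no lifting and no lower bound on $p$ is needed; for $p=2$ we ask that $\eta$ has Darboux coordinates at the generic point. The theorem applies whenever $R^2\pi_*\mc O_X=0$. It also applies to the Hitchin fibration. As a result, for every curve of genus at least $2$ and in every characteristic, ample line bundles on the moduli space of Higgs bundles of coprime rank and degree have no higher cohomology, and neither have their restrictions to any Hitchin fibre. The proof uses the Morita invariance of Hochschild homology.
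\end{abstract}

\maketitle

\section*{Introduction}
Let $X$ be a smooth symplectic variety over an algebraically closed field $k$, and let $\pi:X\to Y$ be a projective morphism. We are interested in whether
$$R^i\pi_*\mc L=0\text{\quad for all $i>0$ and all $\pi$-ample line bundles $\mc L$.}\eqno{(*)}$$
In characteristic $0$ this is the relative Kodaira theorem, because the canonical bundle of $X$ is trivial. In characteristic $p>0$ the best studied example is the moment map of the cotangent bundle of a flag variety. For good $p$, Kumar, Lauritzen and Thomsen \cite{KLT} obtained (*) in that case from a Frobenius splitting, see also \cite[Ch~5]{BriKu}. For ${\rm GL}_n$, Tange \cite{Ta} analysed this splitting further and extended the vanishing to all dominant line bundles.

A Frobenius splitting has to be found anew for each $X$, and often there is none. For example, the moduli space of Higgs bundles on a non-ordinary curve is not Frobenius split. The method of Deligne and Illusie \cite{DI} needs a lifting modulo $p^2$ and a lower bound on $p$ that grows with the dimension. Petrov \cite{Pe} removed this bound for quasi-$F$-split varieties; see also \cite{IY}.

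In this paper we give a different method, which uses the symplectic form itself. Suppose that the form is exact, equal to $d\eta$. Every $1$-form $\theta$ on $X$ has a class $[\theta]$ in the Brauer group of $X$. Our main result, Theorem~\ref{thm.main}, says that (*) holds if the classes $[c\eta]$, $c\in k$, are trivial \'etale locally on $Y$. It is valid in all dimensions and for all $p$, with a mild extra condition on $\eta$ when $p=2$. We deduce (*) in three situations:
\begin{enumerate}[{\rm(1)}]
\item for every such $X$ with $R^2\pi_*\mc O_X=0$ (Theorem~\ref{thm.R2}),
\item for the Hitchin fibration in coprime rank and degree, on every curve of genus $\ge2$ and for every $p$ (Theorem~\ref{thm.higgs}),
\item for the cotangent bundles of flag varieties, bad primes included (Theorem~\ref{thm.flag}).
\end{enumerate}
By (1), Grauert--Riemenschneider vanishing in the single degree $2$ implies Kodaira vanishing in all degrees for an exact symplectic resolution. By (2), the graded spaces of sections that occur in the equivariant Verlinde formula \cite{AGP,HL} do not jump at any prime in the coprime case. Our argument does need ampleness. We prove nothing about line bundles that are only nef, such as $\mc O_X$, and we do not know whether the hypothesis on the Brauer classes can be dropped.

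The idea of the proof is to descend from $\mc L^p$ to $\mc L$, as one does with a Frobenius splitting or in Raynaud's argument in \cite{DI}. Up to Morita equivalence, the algebra $F_*\mc O_X$ on the Frobenius twist $X'$ deforms to an Azumaya algebra of class $[c\eta]$. Where this class is trivial, the deformed algebra is Morita equivalent to $\mc O_{X'}$. Now Hochschild homology is Morita invariant and semicontinuous. So if it vanishes in positive cohomological degrees with coefficients in $\mc L^p=F^*\mc L'$, then it does so with coefficients in $\mc L$. It remains to observe that it contains the cohomology of $\mc L$ as a direct summand.

Deformations of this kind were introduced by Bezrukavnikov and Kaledin \cite{BK}. For $p>2$ their Brauer class was determined in \cite{BV}, and a canonical family of categories over $\mathbb P^1$ was constructed in \cite{BKTV}. Lemma~\ref{lem.deformation} below is an elementary substitute for these results, based on the rescaling in Fedosov's construction \cite{Fed}. The new point is that such a deformation forces cohomology to vanish (Proposition~\ref{prop.criterion}). Earlier work on the triviality of the Brauer classes is mentioned in Section~\ref{s.main}.

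\section{Preliminaries}
\subsection{Notation}
From now on $k$ is algebraically closed of characteristic $p>0$. Varieties are irreducible and, apart from base changes to fields and local rings, schemes are separated and of finite type over $k$. We write $X'$ for the Frobenius twist of $X$ and $F:X\to X'$ for the relative Frobenius morphism. The projection $X'\to X$ is an isomorphism of schemes, though not over $k$. We use a prime to transport points, functions and sheaves along it. Then $F^*\mc L'\simeq\mc L^p$ for a line bundle $\mc L$. If $X$ is smooth we identify $\mc O_{X'}$ with $\mc O_X^p$, so that $f'=f^p$.

A \emph{splitting} of an Azumaya algebra $\mc A$ on $X$ is a vector bundle $\mc E$ with an isomorphism $\mc A\simeq\sEnd(\mc E)$. It exists if and only if the class of $\mc A$ in $\Br(X)$ is $0$. For a smooth variety $X$ the map $\Br(X)\to\Br(k(X))$ is injective, see \cite[IV.2.5, IV.2.6]{Mi}. Given $\pi:X\to Y$ and a closed point $y\in Y$, we call $\mc A$, or its class, \emph{trivial near $y$} if $\mc A$ splits on $X\times_YY_1$ for some \'etale neighbourhood $Y_1$ of $y$. The next lemma is standard.

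\begin{lem}\label{lem.spread}
Let $X$ be projective over an affine scheme $Y$, let $I\subseteq k[Y]$ be an ideal, and let $X_m\subseteq X$ be defined by $I^m$. Let $\mc A$ be an Azumaya algebra on $X$.
\begin{enumerate}[{\rm(i)}]
\item If $\mc A$ has a compatible system of splittings on the $X_m$, then it is trivial near every closed point $y$ of the zero set of $I$.
\item Such a system exists if $\mc A$ splits on $X_1$ and $H^2(X,I^m\mc O_X/I^{m+1}\mc O_X)=0$ for all $m\ge1$.
\end{enumerate}
\end{lem}
\begin{proof}
(i).\ We restrict the splittings to the infinitesimal neighbourhoods of the fibre over $y$. By Grothendieck's existence theorem $\mc A$ then splits after base change to $\widehat{\mc O}_{Y,y}$, and therefore after base change to a finitely generated $k[Y]$-subalgebra $S$ of that ring. By Artin approximation \cite[Thm~1.10]{Ar} there is a $k[Y]$-algebra map $S\to k[Y_1]$ for some affine \'etale neighbourhood $Y_1$ of $y$.\\
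(ii).\ Splittings exist \'etale locally, any two differ by a line bundle, and their automorphisms are the invertible functions. So the obstruction to extending a splitting from $X_m$ to $X_{m+1}$ lies in the second \'etale cohomology group of the kernel of $\mc O_{X_{m+1}}^\times\to\mc O_{X_m}^\times$. This kernel is the coherent sheaf $I^m\mc O_X/I^{m+1}\mc O_X$.
\end{proof}

\subsection{The Brauer class of a $1$-form}\label{s.brauer}
Let $K\supseteq k$ be a field. For $a\in K$ and $b\in K^\times$ let $[a,b)\in\Br(K)$ be the class of the cyclic algebra with generators $u,w$ and relations $u^p-u=a$, $w^p=b$, $wuw^{-1}=u+1$. There is a homomorphism
$$\delta:\Omega^1_K\to\Br(K),\qquad\delta(a\,db/b)=[a,b),$$
see \cite[Sect~9.2]{GS}. It commutes with field extensions. If $K_1/K$ is finite and separable, then $\Omega^1_{K_1}=K_1\ot_K\Omega^1_K$. So the projection formula $\Cor\,[a,b)=[\Tr a,b)$ for $a\in K_1$ and $b\in K^\times$ gives
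\begin{equation}\label{eq.trace}
\delta\circ\Tr_{K_1/K}=\Cor_{K_1/K}\circ\,\delta\,.
\end{equation}

Let $X$ be a smooth variety. Its sheaf $D_X$ of crystalline differential operators is an Azumaya algebra on the twisted cotangent bundle $(T^*X)'$, see \cite[Thm~2.2.3]{BMR}. Let $x_1,\ldots,x_m$ be local \'etale coordinates, with vector fields $\pa_i$ and corresponding fibre coordinates $\xi_i$ on $T^*X$. Then the central element $\xi_i'$ of $D_X$ is $\pa_i^p$. For a $1$-form $\theta=\sum_ig_i\,dx_i$ on $X$ we denote by $\mc D(\theta)$ the pullback of $D_X$ along the section $-\theta'$. So $\mc D(\theta)$ is the quotient of $D_X$ by the relations $\pa_i^p=-g_i^p$, and $\mc D(0)=\sEnd(F_*\mc O_X)$. We define $[\theta]\in\Br(X)$ by requiring that $[\theta]'$ is the class of $\mc D(\theta)$.

Near a given point we may assume that the $x_i$ are invertible. The elements $u_i=-x_i\pa_i$ satisfy $u_i^p-u_i=-x_i^p\pa_i^p$ and $x_iu_ix_i^{-1}=u_i+1$. So $D_X$ is there the tensor product of the cyclic algebras with parameters $(-x_i'\xi_i',x_i')$. It follows that
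\begin{equation}\label{eq.point}
z^*[\theta]=\delta(z^*\theta)\text{\quad for every field-valued point\ }z:\Spec K\to X\,.
\end{equation}
Comparing classes at the generic point, we see that $\theta\mapsto[\theta]$ commutes with pullback along morphisms of smooth varieties. We also see that $D_X$ itself has class $[-\theta_X]'$, where $\theta_X=\sum_i\xi_i\,dx_i$ is the canonical $1$-form on $T^*X$.

\subsection{Hochschild homology}
Let $R$ be $k$ or the polynomial ring $k[\e]$. Let $Z$ be projective over an affine $R$-scheme $W$, let $\mc A$ be a coherent $\mc O_Z$-algebra that is flat over $R$, and let $\mc L$ be a line bundle on $Z$. For $U\subseteq Z$ affine open let $C(U)$ be the Hochschild complex of $\mc A(U)$ over $R$ with coefficients in the bimodule $(\mc A\ot\mc L)(U)$. So in cohomological degree $-m$ it has the term
$$(\mc A\ot\mc L)(U)\ot_R\mc A(U)^{\ot_Rm}\,.$$
Since $\mc O_Z$ is central in $\mc A$, multiplication in the first factor makes $C(U)$ a complex of $k[U]$-modules. Choose a finite affine open cover of $Z$, and form the alternating \v Cech double complex of the presheaf $C$. We denote the $i$-th cohomology group of the total complex by $\bH^i(Z,\mc A,\mc L)$. It is a $k[W]$-module. The following properties are variants of well-known facts, see \cite{Lo}.

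\begin{lem}\label{lem.HH}\
\begin{enumerate}[{\rm(i)}]
\item The modules $\bH^i(Z,\mc A,\mc L)$ do not depend on the cover, are finitely generated, vanish for $i\gg0$, and commute with base change along \'etale morphisms $W_1\to W$ of affine schemes.
\item If $\mc L$ is ample and $l\gg0$, then $\bH^i(Z,\mc A,\mc L^l)=0$ for all $i>0$.
\item If $R=k$ and $\mc E$ is a vector bundle of positive rank, then $\bH^i(Z,\sEnd(\mc E),\mc L)\simeq\bH^i(Z,\mc O_Z,\mc L)$ as $k[W]$-modules.
\item If $R=k$, then $H^i(Z,\mc L)$ is a direct summand of $\bH^i(Z,\mc O_Z,\mc L)$.
\item If $R=k[\e]$ and the subscript $c\in k$ denotes the fibre at $\e=c$, then there are exact sequences
$$\bH^i(Z,\mc A,\mc L)\xrightarrow{\e-c}\bH^i(Z,\mc A,\mc L)\to\bH^i(Z_c,\mc A_c,\mc L_c)\to\bH^{i+1}(Z,\mc A,\mc L)\,,$$
where the third term is formed over $k$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) and (ii).\ Put $S=k[U]$, $\Lambda=\mc A(U)$, $\Lambda^e=\Lambda\ot_R\Lambda^{\rm op}$ and $M=(\mc A\ot\mc L)(U)$. By flatness the homology of $C(U)$ is $\Tor^{\Lambda^e}_*(M,\Lambda)$. Since $\Lambda^e$ is finite over the noetherian ring $S\ot_RS$, each of these groups is finitely generated over $S\ot_RS$, which acts through $S$.

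Let $S\to S_1$ be \'etale, and put $\Lambda_1=S_1\ot_S\Lambda$ and $M_1=S_1\ot_SM$. Then $\Lambda_1^e$ is flat over $\Lambda^e$, and
$$\Lambda_1^e\ot_{\Lambda^e}\Lambda=(S_1\ot_SS_1)\ot_S\Lambda=\Lambda_1\oplus N\,,$$
where the support of $N$ in $\Spec(S_1\ot_RS_1)$ does not meet the diagonal. As $M_1$ is supported on the diagonal, we have $\Tor_*^{\Lambda_1^e}(M_1,N)=0$. Hence
\begin{equation}\label{eq.etale}
\Tor_*^{\Lambda_1^e}(M_1,\Lambda_1)=\Tor_*^{\Lambda^e}(M_1,\Lambda)=S_1\ot_S\Tor_*^{\Lambda^e}(M,\Lambda)\,.
\end{equation}
In particular, the homology groups of the $C(U)$ are the sections of coherent sheaves $\mc H_m\ot\mc L$, $m\ge0$, where $\mc H_m$ does not depend on $\mc L$. There are only finitely many \v Cech degrees, so we get a convergent spectral sequence
$$H^a(Z,\mc H_m\ot\mc L)\Rightarrow\bH^{a-m}(Z,\mc A,\mc L)\,.$$
It is natural for refinements of the cover and for base change. Together with \eqref{eq.etale} this gives (i). Only the finitely many terms with $0\le m<a\le\dim Z$ contribute to positive degrees, so (ii) follows from Serre vanishing.\\
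(iii).\ The non-unital inclusions of $\mc O_Z$ and $\sEnd(\mc E)$ into $\sEnd(\mc O_Z\oplus\mc E)$ induce $\mc O_Z$-linear maps of presheaves of Hochschild complexes. If $\mc E$ and $\mc L$ are free on $U$, then these maps commute with the generalised trace maps to the Hochschild complex of $k[U]$. The latter are quasi-isomorphisms by \cite[Thm~1.2.4]{Lo}. Now use a cover by such $U$.\\
(iv).\ For $\mc A=\mc O_Z$ the differential from degree $-1$ to degree $0$ is zero. So $\mc L$ is a direct summand of $C$.\\
(v).\ The total complex consists of flat $k[\e]$-modules, and its reduction modulo $\e-c$ is the total complex for $(Z_c,\mc A_c,\mc L_c)$.
\end{proof}

\subsection{A criterion for cohomology vanishing}
The next result plays the role that is usually played by a Frobenius splitting.

\begin{prop}\label{prop.criterion}
Let $X$ be projective over an affine scheme $Y$, and let $y\in Y$ be a closed point. Suppose there is a coherent algebra $\mc B$ on $X'\times\bA^1$, flat over $\bA^1$, such that
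\begin{enumerate}[{\rm(a)}]
\item $\mc B_0\simeq F_*\sEnd(\mc V)$ as $\mc O_{X'}$-algebras, for a vector bundle $\mc V$ of positive rank on $X$,
\item for infinitely many $c\in k$ the algebra $\mc B_c$ is Azumaya and trivial near $y'$.
\end{enumerate}
Then $H^i(X,\mc L)_y=0$ for all $i>0$ and all ample line bundles $\mc L$ on $X$.
\end{prop}
\begin{proof}
Call a line bundle $\mc L$ \emph{good} if $\bH^i(X,\mc O_X,\mc L)_y=0$ for all $i>0$. By Lemma~\ref{lem.HH}(iv) it is enough to show that ample line bundles are good. If $\mc L$ is ample, then $\mc L^{p^e}$ is good for $e\gg0$ by Lemma~\ref{lem.HH}(ii). So it is enough to show that $\mc L$ is good when $\mc L^p$ is.

Assume that $\mc L^p$ is good. By (a) and the projection formula, the complex that computes $\bH^i(X',\mc B_0,\mc L')$ is the complex that computes $\bH^i(X,\sEnd(\mc V),\mc L^p)$, with $k[Y']$ acting through the Frobenius morphism of $Y$. That morphism is a homeomorphism which maps $y$ to $y'$. So Lemma~\ref{lem.HH}(iii) gives
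$$\bH^i(X',\mc B_0,\mc L')_{y'}=0\text{\quad for all\ }i>0\,.$$
Pull $\mc L'$ back to $X'\times\bA^1$ and, working over $R=k[\e]=k[\bA^1]$, put
$$M=\bigoplus_{i>0}\bH^i(X'\times\bA^1,\mc B,\mc L')\,.$$
This is a finitely generated $k[Y'\times\bA^1]$-module by Lemma~\ref{lem.HH}(i). By Lemma~\ref{lem.HH}(v) we have $(M/\e M)_{y'}=0$. So, by Nakayama's Lemma, the support of $M$ does not contain $(y',0)$. Being closed, it then contains only finitely many points $(y',c)$.

Choose $c$ as in (b) with $(y',c)$ outside the support of $M$. Then Lemma~\ref{lem.HH}(v) shows that $\bH^i(X',\mc B_c,\mc L')_{y'}=0$ for all $i>0$. Let $Y_1$ be an affine \'etale neighbourhood of $y'$ over which $\mc B_c$ splits. By Lemma~\ref{lem.HH}(i) and (iii), the modules $\bH^i(X',\mc B_c,\mc L')$ and $\bH^i(X',\mc O_{X'},\mc L')$ become isomorphic after base change to $Y_1$. So $\bH^i(X',\mc O_{X'},\mc L')_{y'}=0$ for all $i>0$. But $(X',\mc L',y')$ is obtained from $(X,\mc L,y)$ by base change along an automorphism of $k$. So $\mc L$ is good.
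\end{proof}

\section{The main results}\label{s.main}
Let $X$ be a smooth variety of dimension $2n$. By a \emph{symplectic potential} on $X$ we mean a regular $1$-form $\eta$ for which $\omega=d\eta$ is everywhere nondegenerate. If $p=2$ we require in addition that $\eta=\sum_{i=1}^nf_i\,dh_i$ for some rational functions $f_i,h_i$. This extra condition holds when $X$ shares a dense open subset with a cotangent bundle and $\eta$ is the canonical $1$-form there.

\begin{lem}\label{lem.deformation}
Let $\eta$ be a symplectic potential on $X$. Then there is an algebra $\mc B$ on $X'\times\bA^1$, locally free of finite rank, such that $\mc B_c\simeq\mc D(c^{-2}\eta)$ for all $c\ne0$, and $\mc B_0\simeq F_*\sEnd(\mc V)$ for a vector bundle $\mc V$ of rank $p^n$ on $X$.
\end{lem}
\begin{proof}
Write $\eta=\sum_{i=1}^{2n}g_i\,dx_i$ in local \'etale coordinates. Let $\mc D$ be the pullback of $D_X$ along the morphism $X'\times\Gm\to(T^*X)'$ given by $-\e^{-2p}\eta'$. So $\mc D$ is the quotient of $D_X[\e^{\pm1}]$ by the relations $\pa_i^p=-\e^{-2p}g_i^p$, and its fibre at $c$ is $\mc D(c^{-2}\eta)$. As a left $\mc O_X[\e^{\pm1}]$-module it has the local basis $\pa_1^{b_1}\cdots\pa_{2n}^{b_{2n}}$, $0\le b_i<p$.

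Let $\mc B\subseteq\mc D$ be the subalgebra generated by $\mc O_X[\e]$ and the elements
$$\nabla_v=\e v+\e^{-1}\eta(v)\,,$$
where $v$ runs through the local vector fields. The map $v\mapsto\nabla_v$ is left $\mc O_X$-linear, so locally it is enough to take the $\nabla_i=\e\pa_i+\e^{-1}g_i$. For $f\in\mc O_X$ we have
\begin{equation}\label{eq.relations}
[\nabla_i,f]=\e\,\pa_i(f),\qquad[\nabla_i,\nabla_j]=\omega(\pa_i,\pa_j),\qquad\nabla_i^p=\e^{p-2}\,\pa_i^{p-1}(g_i)\,.
\end{equation}
The first two relations are immediate. The third follows from Jacobson's identity $(\pa+f)^p=\pa^p+f^p+\pa^{p-1}(f)$, which gives
$$\nabla_i^p=\e^p\big(\pa_i^p+\e^{-2p}g_i^p+\e^{-2}\pa_i^{p-1}(g_i)\big)\,.$$
No negative power of $\e$ occurs in \eqref{eq.relations}. So the monomials $\nabla_1^{b_1}\cdots\nabla_{2n}^{b_{2n}}$, $0\le b_i<p$, span $\mc B$ over $\mc O_X[\e]$. They are triangularly related to the above basis of $\mc D$, with powers of $\e$ on the diagonal. So they form a basis of $\mc B$, and $\mc B[\e^{-1}]=\mc D$. It remains to describe $\mc B_0$.

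By \eqref{eq.relations}, $\mc O_X$ is central in $\mc B_0$. So $\mc B_0=F_*\mc W$ for a locally free $\mc O_X$-algebra $\mc W$ of rank $p^{2n}$. It is generated by the images $\bar v$ of the $\nabla_v$, and $[\bar v,\bar w]=\omega(v,w)$. Recall that the $k$-algebra with generators $a,b$ and relations $[a,b]=1$, $a^p=b^p=0$ is the matrix algebra $\End(k[t]/(t^p))$.

Assume $p>2$. Then $(a+b)^p=a^p+b^p$ whenever $[a,b]$ is central. So \eqref{eq.relations} gives $\bar v^p=0$ for all $v$. A local symplectic basis of the tangent sheaf now gives a surjection from the algebra of $p^n\times p^n$ matrices over $\mc O_X$ onto $\mc W$. It is an isomorphism, since the ranks agree.

Assume $p=2$. Then $v\mapsto\bar v^2$ is an $\mc O_X$-valued quadratic form with polar form $\omega$. Comparing ranks we see that $\mc W$ is its Clifford algebra, which is Azumaya because $\omega$ is nondegenerate. Write $\eta=\sum_{i=1}^nf_i\,dh_i$. Then the $f_i$ and $h_i$ are \'etale coordinates on a dense open subset, and their vector fields form a symplectic basis. In these coordinates $\pa_j(g_j)=0$ for all $j$. So on this subset $\mc W$ is a matrix algebra, as before.

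In both cases $\mc W$ is an Azumaya algebra which splits at the generic point of the smooth variety $X$. So it splits on $X$.
\end{proof}

\begin{thm}\label{thm.main}
Let $X$ be a smooth variety with a symplectic potential $\eta$, let $\pi:X\to Y$ be a projective morphism, and let $y\in Y$ be a closed point. Assume that $[c\eta]$ is trivial near $y$ for infinitely many $c\in k$. Then $(R^i\pi_*\mc L)_y=0$ for all $i>0$ and all $\pi$-ample line bundles $\mc L$.
\end{thm}
\begin{proof}
We may assume that $Y$ is affine. Since every element of $k^\times$ has the form $c^{-2}$, the algebra from Lemma~\ref{lem.deformation} satisfies the conditions of Proposition~\ref{prop.criterion}.
\end{proof}

Kubrak and Travkin \cite{KT} showed that the class of every $1$-form is trivial \'etale locally on $Y$ when $R^1\pi_*\mc O_X=R^2\pi_*\mc O_X=0$. We only need general multiples of $\eta$, and for these the second condition is enough.

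\begin{thm}\label{thm.R2}
Let $X$ be a smooth variety with a symplectic potential, and let $\pi:X\to Y$ be a projective morphism with $R^2\pi_*\mc O_X=0$. Then $R^i\pi_*\mc L=0$ for all $i>0$ and all $\pi$-ample line bundles $\mc L$.
\end{thm}
\begin{proof}
We may assume that $Y$ is affine, so that $H^2(X',\mc O_{X'})=0$. Let $\eta$ be the potential, let $t$ be the coordinate on $\bA^1$, and let $\mc A$ be the pullback of $D_X$ along $-t\eta':X'\times\bA^1\to(T^*X)'$. Its fibre at $t=c^p$ is $\mc D(c\eta)$. In particular it splits at $t=0$.

Let $y\in Y$ be a closed point. We apply Lemma~\ref{lem.spread} to $X'\times\bA^1\to Y'\times\bA^1$ and $I=(t)$; the sheaves in part (ii) are all isomorphic to $\mc O_{X'}$. So $\mc A$ splits over an \'etale neighbourhood of $(y',0)$. The image of this neighbourhood is open, so it contains $(y',c^p)$ for all but finitely many $c$. For these $c$ the class $[c\eta]$ is trivial near $y$, and we can apply Theorem~\ref{thm.main}.
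\end{proof}

We now turn to Higgs bundles. Let $C$ be a smooth projective curve of genus $g\ge2$ over $k$, with canonical bundle $\omega_C$, and let $r\ge1$ and $d$ be coprime integers. Let $\mc M$ be the moduli space of stable Higgs bundles $(E,\phi:E\to E\ot\omega_C)$ of rank $r$ and degree $d$. It is a smooth variety of dimension $2n$, where $n=r^2(g-1)+1$. The Hitchin map
$$\pi:\mc M\to A=\bigoplus_{i=1}^rH^0(C,\omega_C^i)\,,$$
given by the characteristic polynomial of $\phi$, is projective and surjective, and $\dim A=n$. For these facts in arbitrary characteristic see \cite{Ni} and \cite[Sect~1.3]{dCZ}.

A tangent vector to $\mc M$ at $(E,\phi)$ gives a first order deformation of $E$, so a class in $H^1(C,\sEnd E)$. Its Serre duality pairing with $\phi$ defines a $1$-form $\eta$ on $\mc M$, and $d\eta$ is the usual symplectic form, see \cite{Hi} and \cite[Sect~4]{BB}. Nondegeneracy holds for all $p$, because $\mc M$ is the symplectic reduction of an open subset of the cotangent bundle of a smooth open part of a Quot scheme by a free action of a projective linear group. On the open subset $T^*\mc N\subseteq\mc M$, where $\mc N$ is the moduli space of stable vector bundles, $\eta$ is the canonical $1$-form. So $\eta$ is a symplectic potential, also for $p=2$.

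Let $\mc S\subseteq T^*C\times A$ be the universal spectral curve. In local coordinates $(x,\xi)$ on $T^*C$ it has the equation $f=\xi^r+a_1\xi^{r-1}+\cdots+a_r=0$. It is finite over $C\times A$. The generic fibre of $\mc S\to A$ is smooth, and generically \'etale over $C$. This is clear for $r=1$, and for $r\ge2$ one sees it as follows. At each point of $T^*C$ the equations $f=\pa_\xi f=0$ impose two independent affine conditions on $A$, since $\omega_C$ is globally generated. The equation $\pa_xf=0$ imposes a third wherever $\omega_C^r$ separates tangent vectors, which it does outside a finite subset of $C$. So the ramification points of all the spectral curves form a set of dimension $\dim A$, and their singular points form a set of smaller dimension.

The next lemma is a form of the classical separation of variables, see \cite{Hu,GNR}. A closely related comparison of $\eta$ and $\theta_C$ in characteristic $p$ is in \cite[Sect~4]{BB}. Since $r$ and $d$ are coprime there is a universal bundle over $\mc N$, and hence a universal Higgs bundle over $k(\mc M)$.

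\begin{lem}\label{lem.separation}
Let $K$ be a finite separable extension of $k(\mc M)$, and let $\Sigma=\mc S\times_A\Spec K$. Then there are finitely many closed points $z_j\in\Sigma$, with residue fields $K_j$ separable over $K$, such that
$$\eta=\pm\sum_j\Tr_{K_j/K}(z_j^*\theta_C)\text{\quad in\ }\Omega^1_K\,.$$
Here $z_j$ is regarded as a morphism $\Spec K_j\to T^*C$.
\end{lem}
\begin{proof}
Let $(E,\phi)$ be the universal Higgs bundle on $C_K$ and let $q:\Sigma\to C_K$ be the projection. Since $\Sigma$ is smooth, $E=q_*\mc P$ for a line bundle $\mc P$ on $\Sigma$, and $\phi$ is multiplication by $\xi\,dx$, see \cite[Prop~3.6]{BNR}. Tensoring $E$ with a line bundle defined over $k$ does not change the deformation classes that define $\eta$. So we may assume that $\mc P$ is very ample. By Bertini's theorem $\mc P=\mc O_\Sigma(\Delta)$, where $\Delta$ is an effective divisor which is \'etale over $K$ and avoids the ramification points of $q$. We take for the $z_j$ the points of $\Delta$.

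To check the formula we may replace $K$ by its separable closure. The points of $\Delta$ are then rational, and we have to show that
\begin{equation}\label{eq.separation}
\eta(\pa)=\pm\sum_{z\in\Delta}(z^*\theta_C)(\pa)
\end{equation}
for all $k$-derivations $\pa$ of $K$, with a sign independent of $\pa$. Let $\pa$ act on $\mc O_C\ot_kK$ through the second factor, and by continuity on the completed local rings of $C_K$. By a \emph{lift} of $\pa$ to a module we mean an additive operator $\nabla$ with $\nabla(fe)=\pa(f)e+f\nabla(e)$. The deformation class of $E$ in the direction $\pa$ is the obstruction to a global lift of $\pa$ to $E$.

The subsheaf $E_0=q_*\mc O_\Sigma=\bigoplus_{i=0}^{r-1}\omega_C^{-i}\ot_kK$ of $E$ is preserved by $\phi$. As a vector bundle it is defined over $k$, so it has a global lift $\nabla$. This is also a lift to $E$ away from $q(\Delta)$. So, if we choose lifts $\nabla_s$ to the completions $\widehat E_s$ for $s\in q(\Delta)$, then
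$$\eta(\pa)=\pm\sum_{s\in q(\Delta)}\Res_s\tr\big(\phi\circ(\nabla-\nabla_s)\big)\,,$$
where the sign only depends on conventions.

Fix $s$, and let $x$ be an \'etale coordinate near $s$ which is defined over $k$. Then $x-x(s)$ is a uniformiser at $s$. Choose a basis of $\widehat E_{0,s}$ adapted to the $\phi$-stable decomposition $\widehat E_{0,s}=\bigoplus_{q(z)=s}\widehat{\mc O}_{\Sigma,z}$. For $z\in\Delta$ the summand has rank one; call its basis vector $e_z$. Replacing each such $e_z$ by $(x-x(s))^{-1}e_z$ gives a basis of $\widehat E_s$. Let $\nabla_s^0$ be the lift that kills the first basis, and let $\nabla_s$ be the lift that kills the second.

Both $\nabla-\nabla_s^0$ and $\phi$ preserve $\widehat E_{0,s}$, so the trace of their product has no residue. The operator $\nabla_s^0-\nabla_s$ is multiplication by $\pa(x(s))/(x-x(s))$ on the summands with $z\in\Delta$, and it is zero on the others. Since $\phi$ acts by $\xi\,dx$, the residue at $s$ is the sum of the terms $\xi(z)\,\pa(x(s))=(z^*\theta_C)(\pa)$ over the points $z\in\Delta$ above $s$. This proves \eqref{eq.separation}.
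\end{proof}

The first step of the next proof, the splitting on spectral curves, is also used in \cite{Gr}.

\begin{thm}\label{thm.higgs}
Let $p$ be any prime, let $C$ be any smooth projective curve of genus $\ge2$ over $k$, and let $r$ and $d$ be coprime. Then $H^i(\mc M,\mc L)=0$ for all $i>0$ and all ample line bundles $\mc L$ on $\mc M$.
\end{thm}
\begin{proof}
Let $y\in A$ be a closed point and let $c\in k$. By Theorem~\ref{thm.main} it is enough to show that $[c\eta]$ is trivial near $y$.

Pull the class $[c\theta_C]\in\Br(T^*C)$ back to $\mc S$. The fibre of the projective morphism $\mc S\to A$ over $y$ has dimension one. So, although it may be singular or non-reduced, its Brauer group is zero, see \cite[Thm~5.6.1]{CTS}, and coherent sheaves on it have no $H^2$. By Lemma~\ref{lem.spread} there is an \'etale neighbourhood $A_1$ of $y$ such that $[c\theta_C]$ becomes zero on $\mc S\times_AA_1$.

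Let $K$ be the function field of a component of the smooth scheme $\mc M\times_AA_1$, and let the $z_j$ be as in Lemma~\ref{lem.separation}. Each $z_j:\Spec K_j\to T^*C$ factors through $\mc S\times_AA_1$. So $\delta(c\,z_j^*\theta_C)=0$ by \eqref{eq.point}. By \eqref{eq.trace} we get
$$\delta(c\eta)=\pm\sum_j\Cor_{K_j/K}\delta(c\,z_j^*\theta_C)=0\text{\quad in\ }\Br(K)\,.$$
So $[c\eta]$ vanishes at all generic points of $\mc M\times_AA_1$, and therefore on $\mc M\times_AA_1$.
\end{proof}

The corollary below includes the global nilpotent cone, and all other fibres with a reducible or non-reduced spectral curve.

\begin{cor}
Let $\mc L$ be an ample line bundle on $\mc M$. Then $\pi_*\mc L$ is locally free and commutes with arbitrary base change. For every scheme-theoretic fibre $\mc M_a$ of the Hitchin map we have $H^i(\mc M_a,\mc L)=0$ for all $i>0$.
\end{cor}
\begin{proof}
We recall why $\pi$ is flat. The group $\Gm$ acts on $\mc M$ by scaling $\phi$, and $d\eta$ has weight one. So at a fixed point $d\eta$ pairs the tangent weights $w$ and $1-w$, and exactly $n$ of the weights are $\le0$. Every point of the projective scheme $\pi^{-1}(0)$ has a limit at $\infty$. So $\dim\pi^{-1}(0)\le n$ by the Bia\l ynicki-Birula decomposition \cite{Bi}. Since $\Gm$ contracts $A$ to $0$, all fibres have dimension $\le n$. As $\mc M$ and $A$ are smooth, $\pi$ is flat.

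The \v Cech complex of $\mc L$ for a finite affine cover is therefore a bounded complex of flat $k[A]$-modules. By Theorem~\ref{thm.higgs} it is exact in positive degrees. So its $H^0$ is flat, and the augmented complex stays exact after any base change.
\end{proof}

Finally we return to flag varieties. For good $p$ the next result is in \cite{KLT}. For the splitting of differential operators near Springer fibres in very good characteristic see \cite[Sect~5]{BMR}.

\begin{thm}\label{thm.flag}
Let $p$ be any prime, let $P$ be a parabolic subgroup of a connected reductive group $G$, and let $\mc L$ be the pullback to $T^*(G/P)$ of an ample line bundle on $G/P$. Then $H^i(T^*(G/P),\mc L)=0$ for all $i>0$.
\end{thm}
\begin{proof}
We may assume that $G$ is semisimple and simply connected. Let $\g$ be its Lie algebra. The moment map $T^*(G/P)\to\g^*$ is projective, and the cohomology groups of $\mc L$ are finitely generated graded $k[\g^*]$-modules. So it is enough to show that their stalks at $0$ vanish. By Theorem~\ref{thm.main} and the scaling action, it is enough to show that $[-\theta_{G/P}]$ is trivial near $0$.

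First let $P=B$ be a Borel subgroup. Let $\mc P$ be the line bundle on $G/B$ whose space of sections is the Steinberg module ${\rm St}$. Then ${\rm St}$ is a simple $\g$-module and $F_*\mc P={\rm St}\ot\mc O_{(G/B)'}$, see \cite[II.3.18, II.3.19]{Jan}. The algebra $\mc A=\mc P\ot D_{G/B}\ot\mc P^{-1}$ on $(T^*(G/B))'$ is Morita equivalent to $D_{G/B}$, so it has class $[-\theta_{G/B}]'$ by Section~\ref{s.brauer}. The fibre of the moment map over $0$ is the zero section, and there $\mc A$ restricts to $\sEnd(F_*\mc P)=\End({\rm St})\ot\mc O_{(G/B)'}$.

The elements of $\g$ act on $\mc P$ by first order differential operators, so they give global sections of $\mc A$. By Burnside's theorem, some element $u$ of the algebra they generate restricts to a rank one idempotent of $\End({\rm St})$. On the subscheme defined by the $m$-th power of the ideal of the zero section we have $(u^2-u)^m=0$. So there $u_m=u^{p^e}$ is a rank one idempotent which does not depend on $e$, provided $p^e\ge m$. The modules $\mc Au_m$ form a compatible system of splittings, and $\mc A$ is trivial near $0$ by Lemma~\ref{lem.spread}(i).

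For general $P\supseteq B$ choose a section of $G/B\to G/P$ over a dense open subset $U$. Pulling back covectors to the points of this section gives a morphism $T^*U\to T^*(G/B)$ over $\g^*$, under which $\theta_{G/B}$ pulls back to $\theta_{G/P}$. So, for some \'etale neighbourhood $Y_1$ of $0$, the class $[-\theta_{G/P}]$ vanishes on $T^*U\times_{\g^*}Y_1$. This is a dense open subset of the smooth scheme $T^*(G/P)\times_{\g^*}Y_1$, so the class vanishes on the latter as well.
\end{proof}

\begin{rems}
1.\ Theorem~\ref{thm.higgs} cannot be obtained from a Frobenius splitting of $\mc M$. Such a splitting would restrict to $T^*\mc N$ and descend to $\mc N$. It would then descend further along the determinant map $\mc N\to{\rm Pic}^d(C)$, which is smooth and projective with connected fibres. But a Frobenius split abelian variety is ordinary, see \cite[Lem~1.1]{MS}. So $\mc M$ is not Frobenius split if $C$ is not ordinary.\\
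2.\ Lift $C$ to the Witt vectors $W(k)$. The relative moduli space $\widetilde{\mc M}$ is smooth over $W(k)$ and has a projective Hitchin map, see \cite[Sect~1.3, 3.1]{dCZ}. Let $\mc L$ be a $\Gm$-linearised ample line bundle on it. The weight spaces of $H^i(\widetilde{\mc M},\mc L)$ are finitely generated over $W(k)$. By Theorem~\ref{thm.higgs} and Nakayama's Lemma they vanish for $i>0$. So for $i=0$ they are free and commute with reduction modulo $p$. Thus $H^0(\mc M,\mc L)$ has the same graded character as in characteristic $0$, where such characters are the subject of the equivariant Verlinde formula \cite{AGP,HL}.
\end{rems}

\end{document}
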